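# Wick's formula for K3 surfaces and the Donaldson–Thomas theory of CHL threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We evaluate all double ramification cycle integrals on a K3 surface in primitive curve classes. This proves the conjecture of Oberdieck, Oberdieck–Pandharipande and van Ittersum–Oberdieck–Pixton, and gives quantum multiplication by divisors on every Hilbert scheme of points of a K3 surface. We then compute the primitive Donaldson–Thomas partition function of every CHL threefold $(K3\times E)/\mathbb Z_N$ and show that it is a meromorphic Siegel modular form. In particular we prove the two modularity conjectures of Bryan and Oberdieck, including the one relating curve counting to Mathieu moonshine, for all $N$.

## 1. Results

Write $\mathbf e(x)=e^{2\pi ix}$, $p=e^z$ and $D=q\,\partial_q$. Put
$$\Theta(z)=(p^{1/2}-p^{-1/2})\prod_{m\ge1}\frac{(1-pq^m)(1-p^{-1}q^m)}{(1-q^m)^2},\qquad \Delta=q\prod_{m\geq1}(1-q^m)^{24},\qquad K=\frac1{\Theta^2\Delta}.$$

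### 1.1. K3 surfaces

Let $S$ be a K3 surface. Give $H=H^*(S,\mathbb C)$ the Mukai pairing: $(1,\mathrm{pt})=1$, and $(\gamma,\gamma')=-\gamma\cdot\gamma'$ on $H^2$. For nonzero integers $a_i$ with sum zero, put
$$\langle\gamma_1[a_1],\dots,\gamma_k[a_k]\rangle_h=\int_{[\overline M_{h,k}(S,\beta)]^{\rm red}}\mathrm{DR}_h(a)\prod_i\mathrm{ev}_i^*\gamma_i,$$
$$Z_\beta(\gamma_1[a_1],\dots,\gamma_k[a_k])=\prod_ia_i^{\deg_{\mathbb C}\gamma_i}\sum_{h\ge0}(-1)^{h+k}z^{2h-2+k}\langle\gamma_1[a_1],\dots,\gamma_k[a_k]\rangle_h .$$
Here $\mathrm{DR}_h$ is the genus $h$ double ramification cycle. These are the connected rubber invariants of $S\times\mathbb P^1$.

Let $Y(x)=\Theta(x+z)/\Theta(x)$. Following [IOP], set $\varphi_m=\operatorname{Res}_{x=0}Y^m\,dx$ for $m\geq0$, and $\varphi_{-m}=-\varphi_m$. The series $\varphi_{mn}$ of [IOP] are characterized by
$$(m+n)\varphi_{mn}=m\varphi_mD\varphi_n+n\varphi_nD\varphi_m \tag{1}$$
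and the condition that each $z$-coefficient is polynomial in $(m,n)$.

**Theorem 1.** *For every primitive effective class $\beta$,*
$$Z_\beta(\gamma_1[a_1],\dots,\gamma_k[a_k])=[q^{\beta\cdot\beta/2}]\;K\sum\ \prod_{\{i,j\}}(\gamma_i,\gamma_j)\varphi_{a_ia_j}\prod_{\{l\}}(\gamma_l,\beta)\varphi_{a_l},$$
*where the sum runs over partitions of $\{1,\dots,k\}$ into pairs and singletons.*

This was conjectured in [O1, OP1] and made explicit in [IOP, Conjectures 1.1 and 1.5]. It is still stated as a conjecture in [OP2, Conjecture 43]. The case $k=0$ is the Katz–Klemm–Vafa formula [MPT], and further special cases are in [O1, O2]. The strongest general result was quasi-Jacobi modularity with holomorphic anomaly equations [O4]. This determines the answer in each degree up to finitely many coefficients.

Through the GW/PT/Hilb correspondences [Ne, O3, O4], Theorem 1 gives the genus zero two-point function of $S^{[n]}$ for all $n$. Hence it gives reduced quantum multiplication by divisors. Imprimitive classes on $S^{[n]}$ follow from the multiple cover formula of [O6].

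### 1.2. CHL threefolds

Let $g$ be a symplectic automorphism of $S$ of order $N$. Let $X=(S\times E)/\mathbb Z_N$ be the CHL threefold, with reduced invariants $\mathsf{DT}_{n,(\gamma,d)}$ as in [BO]. Here $\gamma\in P(\mathrm{NS}(S))$, where $P=\frac1N\sum g^i$.

The coinvariant lattice $\Lambda_g$ is positive definite for the Mukai pairing. Let $r$ be its rank and $r_\lambda$ the multiplicity of the eigenvalue $\lambda$ of $g$ on $H$. The class $\gamma$ determines a coset
$$\delta(\gamma)=\{\alpha\in\Lambda_g\otimes\mathbb Q:\gamma+\alpha\in H^2(S,\mathbb Z)\}\in\Lambda_g^*/\Lambda_g .$$

For $\Omega$ in the Siegel space $\mathbb H_2$ put $s=\mathbf e(\Omega_{11})$, $p=\mathbf e(\Omega_{12})$ and $t=\mathbf e(\Omega_{22})$. Our $s$ is the $q$ of [BO]. Let $C=\{\theta(u)=0\}$ be the genus two curve with period matrix $\Omega$ and marking $A_1,B_1,A_2,B_2$. For $\lambda=\mathbf e(x)$, the Poincaré residue
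$$\omega_\lambda=\operatorname{Res}_C\frac{\theta(u_1-x,u_2)}{\theta(u_1,u_2)}\,du_1\wedge du_2$$
is a differential with multiplier $\lambda$ along $B_1$. Put
$$a_\lambda=\oint_{A_2}\omega_\lambda,\qquad \Pi_\lambda=a_\lambda^{-1}\oint_{B_2}\omega_\lambda .$$
Let $\Pi$ act by $\Pi_\lambda$ on the $\lambda$-eigenspace of $g$, and define
$$\Xi_\delta=c\prod_{\lambda\ne1}a_\lambda^{-r_\lambda/2}\sum_{\alpha\in\delta}\mathbf e\big(\tfrac12(\alpha,\Pi\alpha)\big). \tag{2}$$
The constant $c$ is chosen so that the factor in front of the sum tends to $1$ as $s\to0$.

**Theorem 2.** *Each $\Xi_\delta$ is a holomorphic Siegel modular form of weight $r/2$ for a finite index subgroup of $\mathrm{Sp}_4(\mathbb Z)$. For every CHL threefold and every primitive effective $\gamma\in P(\mathrm{NS}(S))$,*
$$\sum_{d,n}\mathsf{DT}_{n,(\gamma,d)}\,s^{d-1}(-p)^n=-\frac1N\,[t^{\gamma\cdot\gamma/2}]\ \frac{\Xi_{\delta(\gamma)}}{\chi_{10}} .$$

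This answers the first open question of [BO, §0.8].

**Theorem 3.** *The conjectures of [BO, §0.5 and §0.7] hold.*

*(a) For the elliptic CHL model of any order $N$, $\mathsf Z^X=-1/\widetilde\Phi_N$. Here $\widetilde\Phi_N$ is the Borcherds lift of the twisted-twined elliptic genera.*

*(b) For $N=2$, $\mathsf Z^{\rm untw}=\big(-8F_4+8G_4-\frac7{30}E_4^{(2)}(2\Omega)\big)/\chi_{10}$.*

The case $N=1$ is the Igusa cusp form theorem [OPix, OS], which we use. For $N>1$, the leading coefficients in $s$ and in $t$ were known, and one more coefficient conditionally [BO]. The $s$-coefficients of $\mathsf Z^{\rm untw}$ were known to be Jacobi forms [O4].

### 1.3. Method

Under a degeneration of [MPT], fibre and point insertions split off multiplicatively. This was used together with monodromy in [O5]. Our main observation is that splitting and orthogonal symmetry force the whole theory to be Gaussian, as in Maxwell's characterization of the normal law (§§2–4).

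The trace of the resulting operator is computed by sewing a handle onto a torus, in the spirit of [MT] (§5). Genus two curves and Prym periods appear in the physical derivations [DG, FKN]. We prove modularity in §6 and identify the forms in §§7–8.

We use these standard properties of $\mathrm{DR}_h(a)$. It is invariant under $a\mapsto-a$, equals $1$ in genus zero, and is polynomial in $a$ (Pixton–Zagier; see [Sp]). On a separating boundary divisor it restricts to the product of the two double ramification cycles, with balancing weights at the node.

## 2. A relation and a symmetry

By deformation invariance, it suffices to prove Theorem 1 for an elliptic K3 surface of Picard rank two, with section $\sigma_0$ and fibre class $F$. Put
$$f=-F,\qquad e=\sigma_0+F,\qquad\beta_n=e-nf .$$
Then $(e,e)=(f,f)=0$, $(e,f)=1$ and $\beta_n\cdot\beta_n=2n$. Write
$$V=\{e,f\}^\perp=\mathbb C1\oplus V_0\oplus\mathbb C\,\mathrm{pt},\qquad V_0\subset H^2 .$$

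**Lemma 2.1.** *For $\gamma_0\in H^2$,*
$$\begin{aligned}(2h-2+k)\sum_ia_i\langle(\gamma_0\gamma_i)[a_i],\dots\rangle_h=(\gamma_0\cdot\beta)\Big(&\sum_{i<j}(a_i+a_j)\langle(\gamma_i\gamma_j)[a_i+a_j],\dots\rangle_h\\&+\frac12\sum_i\operatorname{sgn}(a_i)\sum_{\substack{b+c=a_i\\ bc>0}}bc\,\langle(\mathrm{diag}_*\gamma_i)[b,c],\dots\rangle_{h-1}\Big).\end{aligned}$$
*The dots denote the unchanged insertions.*

*Proof.* Add two markings $x,y$ of weight zero. We use the relation of [BSSZ] that underlies commutativity in [BR]:
$$\sum\frac{k_1\cdots k_l}{l!}\Big(\mathrm{DR}_{h_1}(a_I,0_x,-k_1,\dots,-k_l)\boxtimes\mathrm{DR}_{h_2}(a_J,0_y,k_1,\dots,k_l)-(x\leftrightarrow y)\Big)=0 .$$
The sum is over $I\sqcup J=\{1,\dots,k\}$, $l\ge1$, $h_1+h_2+l-1=h$, and $k_i>0$ with $\sum k_i=\sum_{i\in I}a_i$. The symbol $\boxtimes$ glues the last $l$ markings. The relation expresses the equivalence of the two boundary points of the Losev–Manin space of positions of $x,y$ in the rubber target.

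Pair it with the reduced class, inserting $\psi_x$ at $x$ and $\gamma_0$ at $y$. By the reduced splitting formula, one vertex carries $\beta$ and the other has degree zero.

The degree zero virtual class of $S$ vanishes in genus at least $2$ and is $c_2(S)$ in genus $1$. A genus one vertex containing $y$ contributes zero because $c_2\gamma_0=0$. If it contains $x$, the dimension constraint leaves only one other special point. That point is a node of nonzero weight, which contradicts balancing. So the degree zero vertex has genus zero.

If this vertex contains $y$, it has one further marking and one node. The dilaton equation on the other vertex gives minus the left side. If it contains $x$, it has either two further markings and one node, or one further marking and two nodes. The divisor equation gives the right side. ∎

**Lemma 2.2.** *For $\beta=\beta_n$, the multilinear forms $Z_\beta$ are invariant under the stabilizer $\mathrm{SO}(H)_\beta$.*

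*Proof.* This group is connected, with Lie algebra $\wedge^2\beta^\perp$. We have $\beta^\perp=V\oplus\mathbb C\beta'$, where $\beta'=e+nf$.

Monodromy gives invariance under $\wedge^2(V_0\oplus\mathbb C\beta')$ [O5, §1.2]. The dimension constraint $\sum(\deg\gamma_i-1)=0$ gives invariance under the grading operator. Lemma 2.1 gives invariance under cup product with any $\gamma_0\in V_0$. In the unstable case $(h,k)=(0,2)$, this last statement follows from the string and divisor equations instead.

So $Z_\beta$ is fixed by a parabolic subgroup of $\mathrm{SO}(V)$. A morphism from a flag variety to a vector space is constant, so $Z_\beta$ is fixed by $\mathrm{SO}(V)$. Finally, $\mathfrak{so}(V)$ and $V_0\wedge\beta'$ generate $\wedge^2\beta^\perp$. ∎

## 3. The theory is Gaussian

Introduce $H$-valued variables
$$v_a=x_af+w_ae+v_a^\perp\qquad(a\neq0,\ v_a^\perp\in V).$$
Let $Z_\beta(v)$ be the exponential generating series with insertions $v_a[a]$, and put $Z(v)=\sum_nq^nZ_{\beta_n}(v)$. Its coefficients lie in the field $\mathbb K=\mathbb C((z))((q))$, and $Z(0)=K$ by [MPT]. The *charge* of a monomial is the sum of its indices. We write $[\ ]_0$ for the charge zero part.

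### 3.1. Degeneration

For $j=1,2$, define $Z^{(j)}(v)$ in the same way for $S$ relative to $j$ smooth fibres, with the unit class at the relative markings. All charges are now allowed: the relative markings receive double ramification weights that balance the total. These markings do not enter the normalizing factors.

For $j=2$, the result does not depend on how the balancing weight is divided. Indeed, a stable map has degree one over the possibly expanded base. Its domain is therefore a rational chain containing the relative markings, with vertical subcurves attached at one node each. On such a boundary stratum, $\mathrm{DR}$ is the product of the cycles of the vertical subcurves, and these do not involve the relative weights. The virtual class is a sum of integral cycles, each mapping into one such closed stratum, so the claim follows.

Define $U$ similarly for $E\times\mathbb P^1$ relative to a fibre $E$. Here we use the ordinary virtual class, the classes $[\mathbb P^1]+d[E]$ with weight $q^d$, a point class at the relative marking, and the power $z^{2h+k}$. Then $U(0)=1+O(z^2)$.

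Degenerate to the normal cone of a fibre. The reduced class splits into the reduced class on $S$ and the ordinary class on $E\times\mathbb P^1$ [MPT]. The relative evaluation map on the $S$ side is constant, with value $\sigma_0\cap E$. So only the term $1\otimes\mathrm{pt}$ of the diagonal of $E$ contributes. The classes $f$ and $\mathrm{pt}$ can be specialized to either side. Hence, for $v'$ with values in $\langle f,\mathrm{pt}\rangle$,
$$Z(v)=\big[Z^{(1)}(v)\,U(v|_E)\big]_0,\qquad Z^{(1)}(v+v')=Z^{(2)}(v)\,U(v|_E+v').$$

Put $\widehat Z(v)=Z^{(1)}(v)U(v|_E)$. Then $Z=[\widehat Z]_0$ and
$$\widehat Z(v+v')/\widehat Z(v)=U(v|_E+v')/U(v|_E). \tag{3}$$
The restriction $v|_E$ depends only on the coefficients of $e$ and $1$. By the dimension constraint, every monomial has equally many insertions of $1$ and of $\mathrm{pt}$. Thus (3) gives
$$\partial_{f[b]}\log\widehat Z=A_b(w),\qquad\partial_{\mathrm{pt}[b]}\log\widehat Z=\sum_cB_{bc}(w)\,(v_c,\mathrm{pt}) \tag{4}$$
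for some series $A_b,B_{bc}$ in $w$ alone. Define
$$\tilde\varphi_b=A_b(0)=\frac{U(f[b])}{U(0)},\qquad\tilde\varphi_{bc}=B_{bc}(0)=\frac{U(\mathrm{pt}[b],1[c])}{U(0)} .$$
The series $\tilde\varphi_b=bz+O(z^3)$ is odd in $b$. Each $z$-coefficient of $\tilde\varphi_{bc}$ is polynomial in $(b,c)$.

**Lemma 3.1.** *We have $B_{bc}=B_{cb}$, and for some series $J(w)$ with $J(0)=K$,*
$$\widehat Z=J(w)\exp\Big(\sum_bx_bA_b(w)+\frac12\sum_{b,c}B_{bc}(w)(v_b^\perp,v_c^\perp)\Big). \tag{5}$$

*Proof.* We first show that $\widehat Z$ is $\mathrm{SO}(V)$-invariant. In charge zero this is Lemma 2.2. For a list $I$ of insertions of charge $-b\ne0$, (4) gives
$$Z(f[b],I)=\tilde\varphi_b\,\widehat Z(I)+\sum_{\emptyset\ne I'\subset I}A_b(I')\,\widehat Z(I\setminus I').$$
The left side and $A_b$ are invariant, and $\tilde\varphi_b\neq0$. So invariance follows by induction on $|I|$.

Now consider the part of $\log(\widehat Z/K)$ of degree $k$ in $v^\perp$, as a family of invariant $k$-linear forms on $V$. For $k\ge3$, (4) shows that these forms vanish when one argument is $\mathrm{pt}$. By invariance they vanish when one argument is isotropic. Isotropic vectors span $V$, so the forms are zero. For $k=1$ there are no nonzero invariants, and for $k=2$ there are only multiples of the pairing. Comparison with (4) gives (5). ∎

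### 3.2. Removing the dependence on $w$

Define the Wick series
$$W_\beta(v)=\Big[[q^{\beta\cdot\beta/2}]\,K\exp\Big(\sum_b\tilde\varphi_b(v_b,\beta)+\frac12\sum_{b,c}\tilde\varphi_{bc}(v_b,v_c)\Big)\Big]_0,\qquad W=\sum_nq^nW_{\beta_n}.$$

**Proposition 3.2.** $Z=W$.

*Proof. Step 1: equality on a subspace.* Setting $w=0$ in (5) gives $Z_\beta=W_\beta$ for insertions in $f^\perp$. By Witt's theorem, $\mathrm{SO}(H)_\beta$ is transitive on isotropic vectors $u$ with $(u,\beta)=1$. So equality holds on $u^\perp$ for every such $u$. By scaling and continuity it holds for every isotropic $u\ne0$. Taking $u\in V_0$ gives
$$Z=W\quad\text{for insertions in }\langle e,f,1,\mathrm{pt}\rangle. \tag{6}$$

*Step 2: $W$ has the shape (5).* Keep finitely many variables $w_b$, and put $\mathcal R=\mathbb K[\zeta^{\pm1}][[w]]$. After the substitution $v_b\mapsto\zeta^bv_b$, the operation $[\ ]_0$ is the constant term in $\zeta$. We have $J\in\mathcal R^\times$ and $A_b\equiv\tilde\varphi_b\zeta^b$ modulo $w$.

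Since $(v_b,\beta_n)=x_b-nw_b$, the exponential defining $W_{\beta_n}$ depends on $n$ only through $\exp(-n\xi)$, where $\xi=\sum w_b\zeta^b\tilde\varphi_b$. Lagrange inversion states that
$$\sum_nq^n[q^n]\big(G\exp(-n\xi)\big)=\frac{G}{1+D\xi}\Big|_{q=\tilde q},\qquad \tilde q\exp\xi(\tilde q)=q .$$
Hence $W$ is also the constant term of an expression (5). Its data $J^*,A^*_b,B^*_{bc}\in\mathcal R$ satisfy $J^*\in\mathcal R^\times$ and $A_b^*\equiv\tilde\varphi_b\zeta^b$ modulo $w$.

*Step 3: such expressions are determined by (6).* Work modulo a fixed power of the ideal $(w)$. By (6), for every polynomial $Q$ over $\mathbb K[w]$,
$$[J\,Q(A)]_0=[J^*Q(A^*)]_0,\qquad[J\,B_{bc}\,Q(A)]_0=[J^*B^*_{bc}\,Q(A^*)]_0 .$$
The elements $A_{\pm1}$ generate the truncated ring over $\mathbb K[w]$, because they do so modulo $w$. The same holds for $A^*_{\pm1}$. Write $B_{bc}=Q_{bc}(A)$. Then
$$\big[J^*\,(B_{bc}^*-Q_{bc}(A^*))\,Q(A^*)\big]_0=0\quad\text{for all }Q.$$
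The element $J^*Q(A^*)$ can be any power of $\zeta$, so $B^*_{bc}=Q_{bc}(A^*)$. Therefore $[J\,Q(A,B)]_0=[J^*Q(A^*,B^*)]_0$ for all polynomials $Q$ in both sets of variables. Expanding the exponentials gives $Z=W$. ∎

## 4. Proof of Theorem 1

It remains to show $\tilde\varphi=\varphi$. We use an elementary fact twice. Fix $m\neq0$. If $\sum_j\epsilon(b_j)$ has the same value for all lists of nonzero integers with sum $m$, then $\epsilon(b)=b\,\epsilon(1)$.

**The relation (1).** Consider a stable map to $E\times\mathbb P^1$ whose domain lies in the double ramification locus. Abel's theorem, summed over the components of the domain, gives $\sum a_i\mathrm{ev}_i=0$ in $E$, with the relative marking $\infty$ included. For two interior markings this reads
$$b(\mathrm{ev}_1-\mathrm{ev}_\infty)=-c(\mathrm{ev}_2-\mathrm{ev}_\infty).$$
Pull back the point class $o$ of $E$ and multiply by $\mathrm{ev}_\infty^*o$. This shows that $b^2\mathrm{ev}_1^*o=c^2\mathrm{ev}_2^*o$ inside the integrals defining $U$. With one interior marking, the same argument gives $\mathrm{ev}_1^*o=0$. Thus
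$$U(e[c])=0,\qquad U(f[b],e[c])=-\tfrac bc\,U(\mathrm{pt}[b],1[c]),$$
and so $\partial_{w_c}A_b(0)=-\frac bc\tilde\varphi_{bc}$.

Take $\sum b_j=-c$ and compute $Z(e[c],f[b_1],\dots,f[b_l])/(K\prod\tilde\varphi_{b_j})$ in two ways. Up to terms depending only on $c$, formula (5) and Proposition 3.2 give respectively
$$-\sum_j\frac{b_j}c\,\frac{\tilde\varphi_{b_jc}}{\tilde\varphi_{b_j}}\qquad\text{and}\qquad\sum_j\frac{\tilde\varphi_{b_jc}-\tilde\varphi_cD\tilde\varphi_{b_j}}{\tilde\varphi_{b_j}} .$$
By the elementary fact,
$$(b+c)\tilde\varphi_{bc}=c\tilde\varphi_cD\tilde\varphi_b+b\tilde\varphi_b\,\eta_c$$
for some $\eta_c$ independent of $b$. Setting $b=-c$ gives $\eta_c=D\tilde\varphi_c$. So $\tilde\varphi$ satisfies (1).

**A recursion.** Let a prime denote $\partial_z$, and put $\tilde\varphi_0=0$. Apply Lemma 2.1 with $\gamma_0=f$ to the insertions $1[1],f[n_1],\dots,f[n_l]$, where $\sum n_j=-1$. We have $f\cdot\beta=-1$ and $\mathrm{diag}_*f=f\otimes\mathrm{pt}+\mathrm{pt}\otimes f$. Using Proposition 3.2 and dividing by $K\prod\tilde\varphi_{n_j}$, we obtain
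$$\frac{(K\tilde\varphi_1)'}K=\sum_j\epsilon(n_j),\qquad\epsilon(n)=\frac1{\tilde\varphi_n}\Big(n\tilde\varphi_{n+1}-\tilde\varphi_1\tilde\varphi_n'-|n|\sum_{\substack{b+c=n\\bc>0}}\frac{\tilde\varphi_b\tilde\varphi_{c1}}c\Big).$$
Since $\epsilon(-1)=-\tilde\varphi_1'$, the elementary fact gives $\epsilon(n)=n\tilde\varphi_1'$.

The first equation now says $(K\tilde\varphi_1^2)'=0$. As $\tilde\varphi_1=z+O(z^3)$, we get $\tilde\varphi_1=\Theta=\varphi_1$. For $n\geq1$, the equation $\epsilon(n)=n\tilde\varphi_1'$ reads
$$\tilde\varphi_{n+1}=\tilde\varphi_1'\tilde\varphi_n+\frac1n\tilde\varphi_1\tilde\varphi_n'+\sum_{\substack{b+c=n\\b,c>0}}\frac1c\,\tilde\varphi_b\tilde\varphi_{c1}.$$
The $\varphi$'s satisfy the same recursion by [IOP, Proposition 1.4]. Induction and (1) give $\tilde\varphi_n=\varphi_n$ for all $n$. Then (1) and polynomiality give $\tilde\varphi_{mn}=\varphi_{mn}$. ∎

## 5. The twisted trace

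### 5.1. A residue formula

Work on the torus $\mathbb C/(2\pi i\mathbb Z+\mathbb Z\log q)$. Put $P_n=0$ for $n>0$ and $P_n=-z$ for $n<0$, so that $\varphi_n=\operatorname{Res}_{P_n}Y^ndx$. Define
$$\mathsf B=d_xd_y\log\Theta(x-y),\qquad\eta_n(x)=\operatorname{Res}_{y=P_n}Y(y)^n\,\mathsf B,\qquad\psi_{mn}=\operatorname{Res}_{P_m}Y^m\eta_n .$$
The only pole of the differential $\eta_n$ is at $P_n$, where $\eta_n+d(Y^n)$ is regular. Its periods along $2\pi i$ and $\log q$ are $0$ and $\varphi_n$.

**Lemma 5.1.** $\varphi_{mn}=\psi_{mn}+|m|\delta_{m+n,0}$.

*Proof.* Let $I_{mn}$ be $(2\pi i)^{-2}$ times the integral of $Y(x)^mY(y)^n\mathsf B$ over small circles with $|x|>|y|\gg|z|$. Taking residues gives $I_{mn}=\psi_{mn}+|m|\delta_{m+n,0}$. On these circles $\rho=\log Y=O(z)$. So the $z$-coefficients of $I_{mn}$ are polynomial in $(m,n)$, and it suffices to verify (1).

Put $\mathsf A=\Theta'/\Theta$. Integrating by parts in $x$ and in $y$ gives
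$$(m+n)I_{mn}=\frac{mn}{(2\pi i)^2}\oint\!\!\oint Y(x)^mY(y)^n\big(\rho'(x)-\rho'(y)\big)\mathsf A(x-y)\,dx\,dy .$$
The addition formula for the Weierstrass $\zeta$-function and the heat equation give
$$(\mathsf A(x)-\mathsf A(y))\mathsf A(x-y)+\mathsf A(x)\mathsf A(y)=D\log\big(\Theta(x)\Theta(y)\Theta(x-y)\big)+\tfrac14E_2 .$$
Subtract this identity from its translate by $(z,z)$:
$$(\rho'(x)-\rho'(y))\mathsf A(x-y)=D\rho(x)+D\rho(y)-\rho'(x)\mathsf A(y+z)-\mathsf A(x)\rho'(y).$$
The last two terms integrate to zero, because $Y^m\rho'$ is a derivative. The first two give (1). ∎

### 5.2. Gaussian integration

The degeneration formula [BO, §1.6] expresses the left side of Theorem 2 as $\frac1{Ns}\sum_{P\beta=\gamma}T_\beta$, where
$$T_\beta=\sum_{d,n}\mathsf{PT}^{S\times\mathbb P^1}_{n+d,(\beta,d)}(\Gamma_g)\,s^d(-p)^n$$
pairs the rubber invariants with the graph of $g$. Every such $\beta$ is primitive. We may ignore effectivity: classes with $\beta\cdot\beta\ge-2$ are effective by Riemann–Roch, and the others contribute zero.

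Apply the GW/PT correspondence for primitive classes [O3], after rigidifying the rubber as in [O4, §6.7]. It identifies $T_\beta$ with the Gromov–Witten gluing sum in which the two ends of the rubber are joined by $g$. Curves of genus $h$ and degree $d$ have weight $(-z^2)^{h-1}s^d$.

One component of the rubber curve carries $\beta$. By the product formula it contributes a double ramification integral [OP1]. The other components are totally ramified tubes.

Closed loops of tubes contribute $\prod_{m>0}\det_H(1-s^mg)^{-1}$. Chains of tubes of degree $m$ joining two markings of the main component contribute $-z^2m\sum_{j\geq1}(s^mg)^j$, applied to the diagonal of $S$. The factors $a_i^{\deg\gamma_i}$ in $Z_\beta$ turn this diagonal into $m^{-2}$ times the inverse Mukai pairing. Therefore
$$T_\beta=-\prod_{m>0}\det{}_H(1-s^mg)^{-1}\ \mathbb E\,[Z_\beta(v)].$$
Here $\mathbb E$ is the formal Gaussian expectation with covariance operator
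$$(\mathsf Cv)_m=-\frac{\kappa_m(g)}{|m|(1-\kappa_m(g))}\,v_{-m},\qquad\kappa_m(\lambda)=s^{|m|}\lambda^{\operatorname{sgn}m}.$$

Now insert Theorem 1 and use the identity
$$\mathbb E\exp\big((j,v)+\tfrac12(v,\Phi v)\big)=\det(1-\mathsf C\Phi)^{-1/2}\exp\tfrac12\big(j,(1-\mathsf C\Phi)^{-1}\mathsf Cj\big)$$
with $j_m=\varphi_m\beta$ and $\Phi=(\varphi_{mn})$. By Lemma 5.1, on the $\lambda$-eigenspace of $g$,
$$1-\mathsf C\Phi=\operatorname{diag}(1-\kappa_m)^{-1}\,(1+M_\lambda),\qquad(M_\lambda)_{mn}=\frac{\kappa_m(\lambda)}{|m|}\psi_{-m,n}.$$
The diagonal factor cancels the closed loops. Put $\mathcal D(\lambda)=\det(1+M_\lambda)$. Consider the system
$$\xi_m+\frac{\kappa_m(\lambda)}{|m|}\Big(\xi_0\varphi_{-m}+\sum_{n\ne0}\psi_{-m,n}\xi_n\Big)=0\qquad(m\ne0). \tag{7}$$
Using its solution with $\xi_0=1$, set $2\pi i\,\Pi_\lambda=\log q+\sum_{m\neq0}\varphi_m\xi_m$. We show below that this agrees with §1.2. The result of the integration is
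$$T_\beta=-[q^0]\ K\prod_\lambda\mathcal D(\lambda)^{-r_\lambda/2}\ \mathbf e\big(\tfrac12(\beta,\Pi\beta)\big).$$

Change variables in this residue from $q$ to $t=\mathbf e(\Pi_1)$. For $g=1$, the Igusa cusp form theorem says exactly that
$$s^{-1}K\,\mathcal D(1)^{-12}\,\frac{d\log q}{d\log t}=\frac1{\chi_{10}}.$$
For general $g$, write $\beta=\gamma+\alpha$ with $\alpha\in\delta(\gamma)$. Then
$$s^{-1}T_\beta=-[t^{\gamma\cdot\gamma/2}]\ \frac1{\chi_{10}}\prod_{\lambda\ne1}\Big(\frac{\mathcal D(\lambda)}{\mathcal D(1)}\Big)^{-r_\lambda/2}\mathbf e\big(\tfrac12(\alpha,\Pi\alpha)\big). \tag{8}$$

### 5.3. Sewing

Take $z\ne0$ and $q$ small. The functions $y_+=1/Y$ and $y_-=Y$ are coordinates on disjoint discs $|y_\pm|\le R$ about $0$ and $-z$. For $|s|\ll R^2$, identify annuli in these discs by $y_+y_-=s$. This gives a genus two curve $C$.

Let $A_1$ be the neck, and let $B_1$ run through the torus from the $y_-$-annulus to the $y_+$-annulus. Let $A_2,B_2$ be the cycles of the torus.

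Cauchy's estimates give $|\psi_{mn}|\le cR^{-|m|-|n|}$. In the Hilbert space with norm $\sum|\xi_m|^2|s|^{-|m|}$, the entries of $M_\lambda$ are thus bounded by
$$c\,(|\lambda|+|\lambda|^{-1})\,(|s|^{1/2}/R)^{|m|+|n|}.$$
So the series above converge for small $s$, uniformly as $q\to0$. The function $\mathcal D$ is holomorphic on $\mathbb C^*$, and Hadamard's inequality gives
$$\log|\mathcal D(\lambda)|\le c\,(1+\log^2|\lambda|). \tag{9}$$

A differential on $C$ cut along the neck, with zero neck period, is uniquely of the form $\xi_0dx+\sum\xi_n\eta_n$. Integrate it against all powers of $Y$ on the two annuli. This shows that it has multiplier $\lambda$ along $B_1$ exactly when (7) holds. Its $A_2$-period is $2\pi i\xi_0$, and its $B_2$-period is $\xi_0\log q+\sum\varphi_n\xi_n$. For $\lambda\ne1$, the neck period vanishes automatically by the residue theorem. Hence the two definitions of $\Pi_\lambda$ agree.

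For $\lambda=1$ we get $\Omega_{22}=\Pi_1$. The other normalized differential is $-d\log Y/2\pi i$, which gives $\mathbf e(\Omega_{11})=s$ and $\mathbf e(\Omega_{12})=p$. So $(s,p,t)$ are the Siegel coordinates of $C$.

**Lemma 5.2.** *For each root of unity $\lambda\ne1$, the ratio $\mathcal D(\lambda)/\mathcal D(1)$ is a nonzero constant multiple of $a_\lambda$.*

*Proof.* First assume that $1,\Omega_{12},\Omega_{22}$ are linearly independent over $\mathbb Q$. Then the flat line bundle with multiplier $\lambda$ is nontrivial for every $\lambda\in\mathbb C^*\setminus\{1\}$. By Riemann–Roch, the solution space of (7) is one-dimensional for every $\lambda\in\mathbb C^*$.

This space is spanned by $\omega_\lambda/(\lambda-1)$, which is holomorphic in $\lambda$ and never zero. At $\lambda=1$ it is a universal constant multiple of $du_2$.

The operator in (7) is Fredholm of index one, and hence surjective. Locally in $\lambda$, adjoin a linear functional taking the value $1$ on our solution. The resulting operator is invertible and differs from the identity by a trace class operator. Cramer's rule for the coordinate $\xi_0$ shows that $\mathcal D(\lambda)$ and $a_\lambda/(\lambda-1)$ have the same zeros, with multiplicity. Their ratio is therefore $\lambda^k\exp\phi(\lambda)$, with $k\in\mathbb Z$ and $\phi$ holomorphic on $\mathbb C^*$.

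The usual estimate for theta functions shows that $a_\lambda/(\lambda-1)$ also satisfies (9). By Jensen's formula, the circular means of $|\operatorname{Re}\phi|$ are $O(1+\log^2|\lambda|)$. So $\phi$ is constant. Evaluating at $\lambda=1$ gives
$$\mathcal D(\lambda)/\mathcal D(1)=c_0\lambda^ka_\lambda/(\lambda-1)$$
with $c_0$ universal. At a root of unity, $\lambda^k$ takes only finitely many values. Continuity in $\Omega$ finishes the proof. ∎

Summing (8) over $\alpha$ proves the formula in Theorem 2.

## 6. Modularity

Let $\mathcal H\subset\mathbb H_2$ be the divisor of products of elliptic curves. Teichmüller space $\mathcal T$ is the universal cover of $\mathbb H_2\setminus\mathcal H$. Let $\mathsf a_i,\mathsf b_i\in H^1(C,\mathbb Z)$ be dual to $A_i,B_i$.

Let $\widetilde C\to C$ be the cyclic cover defined by $\chi=\mathsf b_1\bmod N$. We denote its deck generator by $g$ as well. The group $H_1(\widetilde C,\mathbb Z)$ has a symplectic basis
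$$\widetilde A_1,\ \widetilde B_1,\quad g^i\widetilde A_2,\ g^i\widetilde B_2\qquad(i\in\mathbb Z/N),$$
which $g$ permutes. Modulo invariant cycles, it is free on $\widetilde A_2,\widetilde B_2$ over the ring $\mathcal O=\mathbb Z[g]/(1+g+\dots+g^{N-1})$.

For $\lambda^N=1$ and $\lambda\neq1$, the form $\omega_\lambda$ is a nonzero holomorphic differential on $\widetilde C$. Its $A$-periods are $0$ and $\lambda^ia_\lambda$, so $a_\lambda\ne0$ on $\mathcal T$. The number $\Pi_\lambda=\Pi_{1/\lambda}$ is the eigenvalue of the period matrix $\widetilde\Omega$ on the $\lambda$-eigenspace of $g$. So it lies in the upper half plane.

Let $\Lambda$ be an even positive definite lattice with an isometry $g$ making it an $\mathcal O$-module. Assume that
$$(1-g)\Lambda^*\subset\Lambda,\qquad\text{and}\qquad(\alpha,g^{N/2}\alpha)\in2\mathbb Z\ \text{ for all }\alpha\in\Lambda\text{ if $N$ is even}. \tag{10}$$
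The lattice $\Lambda_g$ satisfies (10). Indeed, $\Lambda_g^*$ is the projection of the unimodular lattice $H^2(S,\mathbb Z)$. Also, a symplectic involution acts on $H^2(S,\mathbb Z)$ by exchanging the two $E_8$ summands.

For $x,y\in\Lambda\otimes\mathbb Q$, define a holomorphic function on $\mathcal T$, normalized as in (2):
$$\Xi_\Lambda[x,y]=c\prod_{\lambda\neq1} a_\lambda^{-r_\lambda/2}\sum_{\alpha\in\Lambda+x}\mathbf e\big(\tfrac12(\alpha,\Pi\alpha)+(\alpha,y)\big).$$
Call another marking *adapted* if it defines the same $\chi$. Denote its data by primes, and write
$$\widetilde A_2'=\mathsf d\widetilde A_2+\mathsf c\widetilde B_2,\qquad\mathsf c,\mathsf d\in\mathcal O.$$
Let $j(\Omega)$ be the usual weight one automorphy factor for $\Omega\mapsto\Omega'$.

**Lemma 6.1.** *The function $j^{r/2}\,\Xi_\Lambda[x,y]$ is a constant linear combination of functions $\Xi'_\Lambda[x',y']$ with $x'\in\mathsf dx-\mathsf cy+\Lambda^*$.*

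*Proof.* The theta quotient defining $\omega_\lambda$ is determined up to a scalar by its polar divisor and its multipliers. The product of its $N$ successive translates by the torsion point corresponding to these multipliers is $1$. So the change of marking alters it only by a translation and a root of unity of bounded order. Up to this root of unity, $\omega'_\lambda=j^{-1}\omega_\lambda$, and so
$$a'_\lambda=j^{-1}\big(\mathsf d(\lambda)+\mathsf c(\lambda)\Pi_\lambda\big)a_\lambda .$$

The change of basis matrix over $\mathcal O$ preserves the equivariant intersection form. It therefore acts symplectically on $\Lambda\oplus\Lambda$, and it carries $\Pi$ to $\Pi'$.

It also preserves the form $(\alpha,\alpha')\bmod2$ on $\Lambda\oplus\Lambda$. Indeed, the discrepancy consists of terms $(\alpha,k\alpha)$, where $k\in\mathcal O$ is fixed by $g\mapsto g^{-1}$. These terms are even by (10).

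The theta transformation formula for the polarization given by $\Lambda$ [Ig, Ch. II, §5] now expresses the old theta constants through the new ones, with the stated characteristics. Its factor $\det(\mathsf c\Pi+\mathsf d)^{1/2}$ cancels against the change of the $a_\lambda$. ∎

**Lemma 6.2.** *Let $\varepsilon$ be a local equation of $\mathcal H$ at a point $E_1\times E_2$, and fix a sheet of $\mathcal T$ nearby. There are an adapted marking and an element $\mathsf v\in\mathcal O$ such that*
$$\Xi'_\Lambda[x',y']=\sum_{\alpha\in\Lambda+x'}\varepsilon^{|(1-g)\mathsf v\alpha|^2/2}\,\phi_\alpha ,$$
*where the $\phi_\alpha$ are holomorphic across $\varepsilon=0$ and the series converges locally uniformly. Moreover,*
$$\mathsf v(1)\,\mathsf d(1)\equiv\pm\int_{E_1}\mathsf b_1\wedge\mathsf a_2\pmod N. \tag{11}$$

*Proof.* The vanishing curve cuts $C$ into two one-holed tori. On the $i$-th torus choose a geometric symplectic pair $(P_i,Q_i)$ with $\chi(P_i)=0$.

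Consider the handlebody with meridians $P_1,P_2$. The character $\chi$ factors through its first homology $\mathbb Z^2$, on which its mapping class group induces all of $\mathrm{GL}_2(\mathbb Z)$. So there is an adapted marking whose $A$-curves are meridians. Modulo invariant cycles, a lift of $P_1$ is then $\mathsf y\widetilde A_2'$ for some $\mathsf y\in\mathcal O$.

Put $n=\chi(Q_1)$ and $\mathsf v=(1+g+\dots+g^{n-1})\mathsf y$. The $N$ lifts of the vanishing curve $[P_1,Q_1]$ have classes $\pm g^i(1-g)\mathsf v\widetilde A_2'$. Each node is smoothed to first order by $\varepsilon$. The standard degeneration of periods [Fay, Ch. III] gives
$$\Pi'_\lambda=|(1-\lambda)\mathsf v(\lambda)|^2\,\frac{\log\varepsilon}{2\pi i}+\text{holomorphic}.$$
When the logarithmic term is absent, the limit lies in the upper half plane.

The Poincaré residue $\omega'_\lambda$ extends to a nonzero section of the dualizing sheaf of the nodal cover. Such a section is determined by its $A$-periods. So $a'_\lambda$ extends holomorphically and does not vanish. This proves the expansion.

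Finally, $\int_{E_1}\mathsf b_1\wedge\mathsf a_2\equiv-n\,\mathsf a_2(P_1)$ modulo $N$. Since $\mathsf a_2$ is divisible by $N$ on invariant cycles, $\mathsf a_2(P_1)\equiv\mathsf y(1)\mathsf d(1)$. This proves (11). ∎

*End of the proof of Theorem 2.* Take $x\in\Lambda^*$ and $y=0$. Then $x'\in\Lambda^*$ in Lemma 6.1. By (10), all exponents in Lemma 6.2 are nonnegative integers. So every branch of $\Xi_\delta$ is single-valued and holomorphic near every point of $\mathcal H$. As $\mathbb H_2$ is simply connected, $\Xi_\delta$ descends to a holomorphic function on $\mathbb H_2$.

Consider the mapping classes that preserve $\chi$ and have a lift whose matrix over $\mathcal O$ is the identity modulo a sufficiently divisible integer. They form a subgroup of finite index. By the congruence invariance of theta constants and the proof of Lemma 6.1, they multiply $\Xi_\delta$ by $j^{r/2}$ times a root of unity of bounded order. Passing to the kernel of this character proves modularity. ∎

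## 7. Proof of Theorem 3(a)

### 7.1. The lattice sum

As in [BO, §4.1], take a generic elliptic K3 surface with an $N$-torsion section $\sigma_1$. Its singular fibres have types $I_m$ with $m\mid N$, and $g$ permutes the components of each fibre transitively.

Let $M=F^\perp/\mathbb ZF$, with $F^\perp$ taken in $\mathrm{NS}(S)$. Let $L=\bigoplus A_{m-1}\subset M$ be spanned by the fibre components. Then $M/L\cong\mathbb Z/N$ is generated by $\sigma_1-\sigma_0$, and all roots of $M$ lie in $L$. The map $1-P$ identifies $M\otimes\mathbb Q$ isometrically with $\Lambda_g\otimes\mathbb Q$. The lattice $L$ satisfies (10), since $g$ acts on it through the Weyl group and its pairing is induced from $H^2(S,\mathbb Z)$.

Put $x_0=(1-P)\sigma_0$. The series $\mathsf Z^X$ sums over the classes $\gamma=P\sigma_0+hF/N$ with $h\geq0$. Their integral lifts $\beta$ satisfy $\beta\cdot F=1$. We may include $h<0$, since then every lift has $\beta\cdot\beta<-2$.

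Modulo $\mathbb ZF$, the lifts correspond bijectively to
$$\alpha\in x_0+M=\bigsqcup_{i\in\mathbb Z/N}g^i(x_0+L).$$
Adding $F$ to $\beta$ raises $\gamma\cdot\gamma/2$ by one. Hence Theorem 2 gives
$$\mathsf Z^X=-\Xi/\chi_{10},\qquad\Xi=\Xi_L[x_0,0].$$
The function $\Xi$ is a linear combination of the $\Xi_\delta$, so it is a holomorphic modular form of weight $r/2$.

### 7.2. The divisor of $\widetilde\Phi_N$

Let $\hat c^{(i,\ell)}$ be the coefficients in the product defining $\widetilde\Phi_N$ [BO, Appendix A]. The nonzero coefficients of negative discriminant are
$$\hat c^{(0,0)}(-1)=2,\qquad\hat c^{(i,\ell)}(4/N-1)=-m_N\quad(N\ge5,\ i\ell\equiv1\bmod N), \tag{12}$$
where $m_5=m_6=2$ and $m_7=m_8=1$.

These values can be read from the tables there. They also follow from the fixed point formula. The twining genus of a nontrivial automorphism is a sum of terms $\Theta(z)^2(\wp(z)-\wp(a))$, one for each fixed point with tangent eigenvalues $e^{\pm a}$. The twisted genera are the modular transforms of the twining genera.

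For $k\in\frac1N\mathbb Z$ and $\ell,j,m,n\in\mathbb Z$, consider the rational class
$$\nu=k\,\mathsf b_1\mathsf a_2+\ell\,\mathsf a_1\mathsf b_2-\tfrac j2(\mathsf a_1\mathsf b_1-\mathsf a_2\mathsf b_2)-m\,\mathsf b_1\mathsf b_2-n\,\mathsf a_1\mathsf a_2$$
on the abelian surface with period matrix $\Omega$. It is orthogonal to $[C]=\mathsf a_1\mathsf b_1+\mathsf a_2\mathsf b_2$ and satisfies $2\nu^2=4k\ell-j^2-4mn$. It has type $(1,1)$ exactly on
$$\nu^\perp=\{\ell\,\Omega_{11}+j\,\Omega_{12}+k\,\Omega_{22}+m+n\det\Omega=0\}.$$

By [B, Theorem 13.3] (see also [DJS, §3]), $\widetilde\Phi_N$ is a meromorphic modular form of weight $10-r/2$ for a finite index subgroup. Its divisor is
$$\sum_{\pm\nu,\ \nu^2<0}\hat c^{(Nk,\ell)}(2\nu^2)\,\nu^\perp .$$

Each component of $\mathcal H$ is $\nu^\perp$ for $\nu=[E_1]-[C]/2$. For this class, $2\nu^2=-1$ and $\ell=\int_{E_1}\mathsf b_1\wedge\mathsf a_2$. So $\widetilde\Phi_N$ has double zeros on the components with $\ell\equiv0\bmod N$. Its only poles have order $m_N$ and lie on the divisors with $2\nu^2=4/N-1$.

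The divisor of $\chi_{10}$ is $2\mathcal H$. The next two lemmas therefore show that $\Xi\,\widetilde\Phi_N/\chi_{10}$ is holomorphic.

**Lemma 7.1.** *$\Xi$ vanishes to order at least two on each component of $\mathcal H$ with $\ell\not\equiv0\bmod N$.*

*Proof.* Apply Lemmas 6.1 and 6.2 to $L$. Every vector $\alpha$ that occurs lies in $\mathsf dx_0+L^*$. We have $(1-g)x_0=\sigma_0-\sigma_1$, and $g$ acts trivially on $L^*/L$. So (11) gives
$$(1-g)\mathsf v\alpha\equiv\pm\ell\,(\sigma_1-\sigma_0)\pmod L .$$
This vector lies in $M\setminus L$. It is neither zero nor a root, so its norm is at least $4$. ∎

**Lemma 7.2.** *For $N\ge5$, $\Xi$ vanishes to order at least $m_N$ on each $\nu^\perp$ with $2\nu^2=4/N-1$.*

*Proof. Step 1: reduction to one fibre.* The theta series of $x_0+L$ is a product over the singular fibres. Say that an $I_N$ fibre has type $\pm i$ if $\sigma_1$ meets its $i$-th component. Then $i$ is a unit modulo $N$.

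On such a fibre, $x_0$ pairs to $1/N$ with each simple root. Number the coordinates of $A_{N-1}\subset\mathbb Z^N$ so that $g$ is the cyclic shift. The factor of this fibre is then the theta series $\vartheta_i=\vartheta_{-i}$ of the coset
$$A_{N-1}+\operatorname{pr}(x_i),\qquad x_i=(ij/N)_{j=0}^{N-1},$$
where $\operatorname{pr}$ is orthogonal projection to $A_{N-1}\otimes\mathbb Q$.

The reducible fibres for $N=5,6,7,8$ are respectively
$$4I_5,\qquad2I_6+2I_3+2I_2,\qquad3I_7,\qquad2I_8+I_4+I_2 .$$
A torsion section has height zero, so $\sum i(m-i)/m=4$, summed over the fibres. This forces each type of $I_N$ fibre to occur exactly $m_N$ times.

For our $\nu$, put $i=Nk$. The equation $2\nu^2=4/N-1$ shows that $i\ell\equiv1\bmod N$ and that $j$ is odd. It suffices to prove $\vartheta_i=0$ on $\nu^\perp\setminus\mathcal H$.

*Step 2: a vanishing criterion.* Let $\tilde\theta$ be the Riemann theta function of $\widetilde C$, and put $x=(0,x_i)\in\mathbb Q^{N+1}$. The $N$ cosets of $A_{N-1}$ in $A_{N-1}^*+\operatorname{pr}(x_i)$ are permuted transitively by $g$. So they all have theta series $\vartheta_i$.

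Split the summation variable of $\tilde\theta$ into its invariant and coinvariant parts. For $g$-invariant $u$ this gives
$$\tilde\theta(\widetilde\Omega x+u)=\vartheta_i\cdot\phi(u),$$
where $\phi$ is not identically zero.

Let $\mathcal J$ be the Jacobian of $\widetilde C$. The fixed locus $\mathcal J^g$ is connected of dimension two, because $g$ permutes a basis of homology. Thus $\vartheta_i=0$ as soon as $\tilde\theta$ vanishes on $\pm\widetilde\Omega x+\mathcal J^g$.

*Step 3: a coset inside the theta divisor.* The construction is in the spirit of Raynaud's bundles [Ra]. The class $\mu=\nu+[C]/2$ has type $(1,1)$ and satisfies
$$\mu\equiv\tfrac iN\,\mathsf b_1\mathsf a_2\pmod{H^2(\mathbb Z)},\qquad\mu\cdot C=1,\qquad\mu^2=2/N .$$
Let $\widetilde{\mathcal A}$ be the degree $N$ cover of $\operatorname{Jac}(C)$ defined by $\chi$. It contains $\widetilde C$ as an ample curve. On $\widetilde{\mathcal A}$ the class $\mu$ is integral, with $\mu^2=2$ and $\mu\cdot\widetilde C=N$. So it is a principal polarization.

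Every line bundle $\mathcal L$ of class $\mu$ therefore has a nonzero section. This section does not vanish identically on $\widetilde C$, because $(\mu-\widetilde C)\cdot\widetilde C=-N<0$. The curve $\widetilde C$ has genus $N+1$, so all restrictions $\mathcal L|_{\widetilde C}$ lie in the theta divisor of $\operatorname{Pic}^N(\widetilde C)$.

Identify this divisor with $\{\tilde\theta=0\}\subset\mathcal J$. The identification is $g$-equivariant, since $\tilde\theta$ is $g$-invariant. The restrictions form a coset $w+\mathcal J^g$.

On $\widetilde{\mathcal A}$, the map $g$ is translation by $B_1$. So $g^*\mathcal L\otimes\mathcal L^{-1}$ is flat, with character
$$\mathbf e(\pm\mu(B_1,\cdot))=\mathbf e(\pm i\,\mathsf a_2/N).$$
This character equals $\mathbf e(\pm i/N)$ on every $g^j\widetilde A_2$ and is trivial on the other basis cycles. In $\mathcal J$ we therefore have
$$(g-1)w=\pm\widetilde\Omega\,(0,\tfrac iN,\dots,\tfrac iN)=\pm(g-1)\widetilde\Omega x .$$
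Hence $w\in\pm\widetilde\Omega x+\mathcal J^g$, and Step 2 gives $\vartheta_i=0$. ∎

So $\Xi\,\widetilde\Phi_N/\chi_{10}$ is a holomorphic Siegel modular form of weight zero, and hence constant. The constant is $1$, because the coefficients of $s^{-1}$ in $\mathsf Z^X$ and $-1/\widetilde\Phi_N$ agree [BO, Theorem 0.1]. This proves Theorem 3(a). ∎

## 8. Proof of Theorem 3(b)

For $N=2$ we have $\Lambda_g=E_8(2)$, and $\Pi=\Pi_{-1}$ is a scalar. Untwisted classes have $\delta=0$, so $\mathsf Z^{\rm untw}=-\Xi_0/(2\chi_{10})$. The lattice sum in $\Xi_0$ is
$$E_4(2\Pi)=\theta_{00}(\Pi)^4\theta_{01}(\Pi)^4+\tfrac1{16}\theta_{10}(\Pi)^8 .$$

The Schottky–Jung relations [FR] say that the ratio
$$\theta_{uv}(\Pi)^2\big/\big(\theta_{0u0v}(\Omega)\,\theta_{0u1v}(\Omega)\big)$$
is the same for the three even characteristics $uv$. Use the notation of [BO, §2.5]:
$$\mathsf Y=(\theta_{0000}\theta_{0001}\theta_{0010}\theta_{0011})^2,\qquad\mathsf T=(\theta_{0100}\theta_{0110})^4/256 .$$
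Then $\Xi_0=\varkappa\,(\mathsf Y+16\mathsf T)$, where $\varkappa$ is the fourth power of this ratio times the prefactor in (2).

Among the theta series of the cosets of $E_8(2)$ in its dual are three with leading exponents $0$, $\frac12$ and $1$. They span the three-dimensional space of weight $4$ forms for $\Gamma(2)$. So $\varkappa\mathsf Y$ and $\varkappa\mathsf T$ are linear combinations of the $\Xi_\delta$. By Theorem 2 they are holomorphic modular forms of weight $4$.

Distinct even theta constants have no common zero on $\mathbb H_2$, so neither do $\mathsf Y$ and $\mathsf T$. Hence $\varkappa$ is a holomorphic modular form of weight zero. Comparing constant terms gives $\varkappa=1$, and therefore
$$\mathsf Z^{\rm untw}=-\frac{\mathsf Y+16\mathsf T}{2\chi_{10}} .$$

Finally, [BO, §2.5] gives the following expressions, with two further generators $\mathsf X$ and $\mathsf Z$:
$$F_4=\tfrac1{960}(\mathsf X^2+3\mathsf Y+3072\mathsf Z+960\mathsf T),\qquad G_4=\tfrac1{120}\mathsf X^2-\tfrac3{80}\mathsf Y-\tfrac{12}5\mathsf Z,$$
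$$E_4^{(2)}(2\Omega)=\tfrac14\mathsf X^2+\tfrac34\mathsf Y-192\mathsf Z .$$
Substituting them gives $-8F_4+8G_4-\frac7{30}E_4^{(2)}(2\Omega)=-\frac12\mathsf Y-8\mathsf T$, as required. ∎
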